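\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\nei}{\mathrm{ne}}
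\newcommand{\dia}[1]{\langle #1\rangle}
\newcommand{\mat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}

\begin{document}

\title[The torsion of $J_1(N)$ over number fields]{Weight one forms and the torsion of $J_1(N)$ over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the torsion subgroup of $J_1(N)$ over an arbitrary number field $K$, for every $N$, away from a finite set of primes depending only on $K$. It is the direct sum of its cuspidal part and of an explicit group, indexed by the newforms of weight one which occur in the Artin factorisation of the zeta function of $K$. These newforms are thus the exact obstruction to extending Ogg's conjecture to $K$, away from the excluded primes. The proof uses Fourier expansions of torsion points and the unbounded denominators theorem.
\end{abstract}

\maketitle

\section{Introduction}

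\subsection{Statement of the main results}

Let $J_1(N)$ be the Jacobian of the modular curve $X_1(N)$ over $\Q$, and let $\CC_1(N)$ be the finite subgroup generated by the differences of cusps. The classes of Galois invariant cuspidal divisors form a subgroup $\CC_1^\Q(N)$, whose order was computed by Brunault \cite{Bru26}. Najman, Nie, Wei, Zhu and Zou \cite{NNWZZ26} have since proved that $\CC_1^\Q(N)$ is the whole of $J_1(N)(\Q)_\tors$, which is the analogue for $X_1(N)$ of Ogg's conjecture. In this paper we find what replaces this statement over an arbitrary number field.

Let $K$ be a number field of discriminant $D_K$, let $L$ be its Galois closure, and put $G=\Gal(L/\Q)$. Let $K_0=K\cap\Q^\ab$ be the maximal abelian subfield of $K$, of conductor $M$. We denote by $S_K$ the set of prime factors of $6\,|G|\,D_K\,\varphi(M)$, and we write $\CC_1(N)(K)=\CC_1(N)\cap J_1(N)(K)$.

For an irreducible complex representation $\rho$ of $G$, let $N_\rho$ be its Artin conductor, and let $m_\rho=\dim\rho^{\Gal(L/K)}$ be the exponent of $L(\rho,s)$ in the Artin factorisation of $\zeta_K(s)$. Let $\WW_K$ be the set of those $\rho$ which are two-dimensional and odd, and satisfy $m_\rho>0$. By \cite{KW09}, each $\rho\in\WW_K$ comes from a cuspidal newform of weight one and level $N_\rho$.

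\begin{theorem}\label{main thm}
Let $K$ be a number field. For every integer $N\geqslant1$ and every prime $\ell\notin S_K$, the subgroup $\CC_1(N)(K)[\ell^\infty]$ is a direct summand of $J_1(N)(K)[\ell^\infty]$, and
\begin{equation*}
J_1(N)(K)[\ell^\infty]\;\cong\;\CC_1(N)(K)[\ell^\infty]\;\oplus\bigoplus_{\substack{\rho\in\WW_K\\ N_\rho\mid N}}\;\bigoplus_{\delta\mid N/N_\rho}(\Z_\ell/\delta\Z_\ell)^{2m_\rho}.
\end{equation*}
\end{theorem}

The set $S_K$ does not depend on $N$. In particular the theorem applies to primes dividing $N$ to any power, and all the non-cuspidal torsion in the formula lies at such primes. Taking $N=N_\rho\ell$, we obtain the following criterion.

\begin{corollary}\label{cor criterion}
Let $\ell\notin S_K$. The group $J_1(N)(K)[\ell^\infty]$ is cuspidal for every $N$ if and only if $\WW_K$ is empty.
\end{corollary}

The set $\WW_K$ is empty if $K$ is totally real, or if $K$ has degree $n\geqslant4$ and $G$ is the symmetric group on $n$ letters. It is not empty if $K$ is a complex cubic field. For example, let $K$ be the cubic field of discriminant $-23$, so that $S_K=\{2,3,23\}$. Away from these three primes we have, for every $n\geqslant1$,
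\begin{equation*}
J_1(23n)(K)_\tors\;\cong\;\CC_1^\Q(23n)\oplus\bigoplus_{\delta\mid n}(\Z/\delta\Z)^2.
\end{equation*}

Write $\sigma_0(n)$ for the number of divisors of $n$. The square of the product of these divisors is $n^{\sigma_0(n)}$, so that Brunault's formula extends as follows.

\begin{corollary}\label{cor order}
Assume that $K_0=\Q$. Then, up to powers of the primes in $S_K$,
\begin{equation*}
|J_1(N)(K)_\tors|=|\CC_1^\Q(N)|\prod_{\substack{\rho\in\WW_K\\ N_\rho\mid N}}\Bigl(\frac{N}{N_\rho}\Bigr)^{m_\rho\,\sigma_0(N/N_\rho)}.
\end{equation*}
\end{corollary}

The new factors have the same shape as the factors $(N/N_\chi)^{\frac12\sigma_0(N/N_\chi)}$ attached to Dirichlet characters in \cite[Theorem 1.1]{Bru26}.

Theorem \ref{main thm} is deduced from a statement about one Artin representation at a time. Fix a prime $\ell\nmid6|G|$ which is unramified in $L$. Let $\OO$ be the ring of integers of the unramified extension $E=\Q_\ell(\mu_{|G|})$. Every irreducible representation $\rho$ of $G$ can be realised on a free $\OO$-module, and its reduction $\bar\rho$ is absolutely irreducible. We put
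\begin{equation*}
W_\rho(N)=\Hom_{\OO[G]}\bigl(\rho,\;J_1(N)(L)_\tors\otimes_\Z\OO\bigr).
\end{equation*}

\begin{theorem}\label{thm rho}
Let $\rho$ be an irreducible representation of $G$ of dimension at least $2$. If $\rho$ is two-dimensional and odd, and $N_\rho$ divides $N$, then
\begin{equation*}
W_\rho(N)\cong\bigoplus_{\delta\mid N/N_\rho}(\OO/\delta\OO)^2.
\end{equation*}
In all other cases $W_\rho(N)=0$.
\end{theorem}

The isomorphism is explicit. A torsion point over $L$ has Fourier coefficients in $\OO_L\otimes\Q_\ell/\Z_\ell$. We show that the first coefficient identifies the ordinary part of $W_\rho(N_\rho\ell^k)$ with the $\rho$-part of $\OO_L/\ell^k\OO_L$ (Proposition \ref{pro ordinary}). The exponent $2$ is therefore the multiplicity of $\rho$ in the ring of integers of $L$. All the other points come from these by the degeneracy maps $z\mapsto\delta z$.

Two things are left open. We do not compute the group structure of the cuspidal summand. At the primes in $S_K$ we only bound an exponent (Proposition \ref{pro all primes}).

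\subsection{Comparison with known results}

Ogg's conjecture for $J_0(p)$ is a theorem of Mazur \cite{Maz77}, and its analogue for $J_1(p)$ was proved by Ohta \cite{Oht13} away from $2$. The case of general level is \cite[Theorems 1.1 and 1.2]{NNWZZ26}, where the history of the problem can also be found. Over abelian fields, and away from certain primes, cuspidality results are due to Ren \cite{Ren19}, to Lupoian \cite{Lup26} and to Najman et al. \cite[Theorem 1.7]{NNWZZ26}. We quote the last of these for the torsion over $K_0$. Lupoian \cite[Section 1]{Lup26} asks whether there are number fields over which the torsion of a modular Jacobian is generated by cusps. Corollary \ref{cor criterion} determines all such fields for the family $J_1(N)$, away from $S_K$. We are not aware of an earlier determination of the torsion over non-abelian fields.

It is classical that a form of weight one is congruent to forms of weight two \cite{DS74}. When $\ell$ exactly divides $N$, the multiplicity of $\bar\rho$ in the kernel of a maximal Hecke ideal was studied by Gross \cite{Gro90} and Edixhoven \cite{Edi92}. Wiese \cite{Wie07} showed that it exceeds one when the Frobenius at $\ell$ is scalar. Theorem \ref{thm rho} concerns all powers of $\ell$, both in the level and in the order of the points, and its answer does not depend on the Frobenius at $\ell$. When this Frobenius is not scalar, it may be possible to recover the theorem from Emerton's local-global compatibility \cite{Eme11}. We make no use of the $p$-adic Langlands correspondence.

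Two ideas are borrowed from earlier work. The first is to lower the level of a torsion point by applying the theorem of Calegari, Dimitrov and Tang \cite{CDT25} to a root of $f(z+1/\ell)/f(z)$. It comes from \cite{NNWZZ26}, where it is applied to rational points, and our Fourier coefficients are a version over number fields of the \emph{patterns} of that paper. The second is the doubling of a weight one form into $g(z)$ and $g(\ell z)$, as used by Wiese \cite{Wie14} and by Calegari and Geraghty \cite{CG18}.

\subsection{Organisation of the paper}

Section \ref{sec hecke} describes the Hecke action on $W_\rho(N)$, and Section \ref{sec fourier} introduces the Fourier coefficients of torsion points. We bound $W_\rho(N)$ from above in Section \ref{sec descent}, and we construct points from forms of weight one in Section \ref{sec construction}. The two bounds are compared in Section \ref{sec proof}. Section \ref{sec excluded} discusses the excluded primes.

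\section{The Hecke action}\label{sec hecke}

We use the model of $X_1(N)$ whose rational functions are the modular functions with $q$-expansion in $\Q((q))$, so that the cusp $\infty$ is rational. The Atkin--Lehner map identifies it over $\Q$ with the model used in \cite{Bru26}, and preserves the set of cusps. We view $J_1(N)$ as the Picard variety. If $g$ is a non-zero cusp form of weight one on $\Gamma_1(N)$, then $g^2$ is a cusp form of weight two, so that $N\geqslant11$. Hence $N_\rho\geqslant11$ for odd irreducible $\rho$ of dimension two. Since $J_1(N)=0$ for $N\leqslant10$, we may assume that $N\geqslant11$. We write $N=N^{(\ell)}\ell^k$ with $\ell\nmid N^{(\ell)}$.

The Hecke correspondences act on modular functions by the formulas
\begin{equation}\label{eq hecke}
U_pf=\prod_{j=0}^{p-1}f\Bigl(\frac{z+j}{p}\Bigr)\quad(p\mid N),\qquad T_pf=(\dia{p}f)(pz)\prod_{j=0}^{p-1}f\Bigl(\frac{z+j}{p}\Bigr)\quad(p\nmid N),
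\end{equation}
and compatibly on divisors and on $J_1(N)$. Logarithmic differentiation turns them into the usual operators in weight two. We set $T_p=U_p$ for $p\mid N$, and define $T_m$ by the usual recursion. When $dN$ divides $N'$, the map $f(z)\mapsto f(dz)$ induces $V_d\colon J_1(N)\to J_1(N')$. All these maps are defined over $\Q$. If $F_p$ is an arithmetic Frobenius at $p\nmid N\ell$, then the Eichler--Shimura relation on $J_1(N)[\ell^\infty]$ reads
\begin{equation}\label{eq ES}
T_p=F_p+p\dia{p}F_p^{-1}.
\end{equation}

For a newform $f$ of weight two and character $\varepsilon_f$, let $\rho_f$ be the $\ell$-adic representation in which $F_p$ has trace $a_p(f)$ and determinant $p\varepsilon_f(p)$. Over $\overline{\Q}_\ell$, the Tate module of $J_1(N)$ is a sum of representations $\rho_f$ with $f$ of level dividing $N$. We will use three theorems of Carayol.
\begin{itemize}
\item[(C1)] At a prime $p\neq\ell$, the conductor of $\rho_f$ is the $p$-part of the level of $f$, and the Euler factor of $f$ is given by Frobenius on the inertia coinvariants of $\rho_f$ \cite{Car86}.
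\item[(C2)] The prime-to-$\ell$ conductor of the reduction of $\rho_f$ divides the level of $f$ \cite{Car89}.
\item[(C3)] A residually absolutely irreducible representation over a complete local ring is determined by its traces, and can be realised over the ring which they generate \cite{Car94}.
\end{itemize}

Let $\chi\colon G_\Q\to\widehat{\Z}^\times$ be the cyclotomic character, and put $\eta(\sigma)=\chi(\sigma)\dia{\chi(\sigma)}$. This is a multiplicative family of automorphisms of $J_1(N)_\tors$ commuting with $G_\Q$. By \eqref{eq ES} and Chebotarev's theorem,
\begin{equation}\label{eq central}
\sigma+\eta(\sigma)\sigma^{-1}\ \textrm{ commutes with $G_\Q$ on $J_1(N)_\tors$, for every $\sigma\in G_\Q$.}
\end{equation}

\begin{lemma}\label{lem eigen}
Let $\rho$ be irreducible of dimension at least $2$, and assume that $W_\rho(N)\neq0$. Then $\rho$ is two-dimensional and odd, and $N_\rho$ divides $N$. On $W_\rho(N)$ we have
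\begin{equation*}
\eta(\sigma)=\det\rho(\sigma)\quad(\sigma\in G_\Q),\qquad T_p=\tr\rho(F_p)\quad(p\nmid N\ell).
\end{equation*}
Moreover $W_\rho(N)$ is killed by $\ell^k$.
\end{lemma}

\begin{proof}
The $\rho$-isotypic part of $J_1(N)(L)_\tors\otimes\OO$ is $\rho\otimes W_\rho(N)$. Hence $\bar\rho$ is a constituent of the reduction of some $\rho_f$, and so it is two-dimensional and odd. Since $\ell\nmid2|G|$, the representation $\rho$ is odd as well, and it has the same conductor as $\bar\rho$. Thus $N_\rho\mid N$ by (C2).

The Hecke operators act on $\rho\otimes W_\rho(N)$ through the second factor. By the Cayley--Hamilton theorem, the operator \eqref{eq central} acts as
\begin{equation*}
\tr\rho(\sigma)+\rho(\sigma)^{-1}\otimes\bigl(\eta(\sigma)-\det\rho(\sigma)\bigr).
\end{equation*}
As it commutes with $G$, it too acts through the second factor. If $\bar\rho(\sigma)$ is not scalar, then $1$ and $\rho(\sigma)^{-1}$ belong to an $\OO$-basis of $\mathrm{End}(\rho)$, which forces $\eta(\sigma)=\det\rho(\sigma)$. Such elements $\sigma$ generate $G_\Q$, so this holds for all $\sigma$. The formula for $T_p$ now follows from \eqref{eq ES}.

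Finally, choose $\sigma$ such that $\chi(\sigma)$ has component $1+\ell^k$ at $\ell$ and $1$ elsewhere. Then $\eta(\sigma)=1+\ell^k$, while $\det\rho(\sigma)=1$ because $\rho$ is unramified at $\ell$.
\end{proof}

This proves the last assertion of Theorem \ref{thm rho}. From now until Section \ref{sec proof}, we assume that $\rho$ is irreducible, two-dimensional and odd, and that $N_\rho\mid N$. We write $\varepsilon=\det\rho$, seen as a Dirichlet character modulo $N_\rho$.

Let $\T$ be the $\OO$-algebra generated by the operators $T_p$ and $\dia{p}$ for $p\nmid N\ell$. It is reduced, and finite flat over $\OO$. Let $\m$ be the ideal generated by $\ell$ and the elements $T_p-\tr\rho(F_p)$ and $p\dia{p}-\varepsilon(p)$. It is maximal if $W_\rho(N)\neq0$, and in that case $W_\rho(N)$ is a $\T_\m$-module on which every element acts as a scalar. Whenever $\m$ is maximal, (C3) provides a representation $\rho_\m\colon G_\Q\to\GL_2(\T_\m)$ lifting $\bar\rho$ and interpolating the relevant $\rho_f$.

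\begin{lemma}\label{lem Up}
Let $p$ be a prime factor of $N^{(\ell)}$, and let $e=v_p(N/N_\rho)$. Then $U_p$ is annihilated on $W_\rho(N)$ by a monic polynomial of degree $e+1$ with coefficients in $\OO$.
\end{lemma}

\begin{proof}
We may assume that $W_\rho(N)\neq0$. Let $I$ be an inertia group at $p$, let $\phi$ be a lift of Frobenius, and let $I'\subset I$ be the kernel of the $\ell$-primary tame character. The profinite group $I'$ has order prime to $\ell$, and $\rho(I')=\rho(I)$. So the $I'$-invariants of $\rho_\m$ form a direct summand, free of rank $r=\dim\rho^I$. Let $P\in\T_\m[X]$ be the characteristic polynomial of $\phi$ on this summand. Note that $e+1-r\geqslant0$, since $r=2$ implies $p\nmid N_\rho$.

Let $f$ be a newform belonging to $\m$, let $p^c$ be the $p$-part of its level, and let $r_f$ be the dimension of the coinvariants $(\rho_f)_I$. The representations $\rho_f$ and $\rho$ have the same Swan conductor, so that $c+r_f=v_p(N_\rho)+r$ by (C1). On the span of the forms $f(p^iz)$ with $0\leqslant i\leqslant v_p(N)-c$, the characteristic polynomial of $U_p$ is therefore
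\begin{equation*}
X^{v_p(N)-c+1-r_f}\det\bigl(X-\phi\mid(\rho_f)_I\bigr)=X^{e+1-r}\det\bigl(X-\phi\mid(\rho_f)_I\bigr).
\end{equation*}
Since $(\rho_f)_I$ is a quotient of the $I'$-invariants of $\rho_f$, this divides the specialisation of $X^{e+1-r}P(X)$ at $f$. Thus $U_p^{e+1-r}P(U_p)$ kills the $\m$-component of the Tate module, and hence $W_\rho(N)$. The coefficients of $P$ act on $W_\rho(N)$ as scalars.
\end{proof}

\section{Fourier coefficients of torsion points}\label{sec fourier}

Let $R=\OO_L\otimes\Z_\ell=\prod_{\lambda\mid\ell}\OO_\lambda$. This ring is \'etale over $\Z_\ell$, so it has a Frobenius automorphism, which commutes with $G$. Let $\Phi$ be the endomorphism of $R[[q]]$ which acts by Frobenius on $R$ and sends $q$ to $q^\ell$. By the Dieudonn\'e--Dwork lemma, the map
\begin{equation*}
\Lambda\colon1+qR[[q]]\longrightarrow qR[[q]],\qquad\Lambda(u)=\Bigl(1-\frac{\Phi}{\ell}\Bigr)\log u,
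\end{equation*}
is an isomorphism of groups.

A function on $X_1(N)$ defined over $L$ which is holomorphic on the upper half-plane $\h$ has a $q$-expansion with bounded denominators. Any non-zero function $f$ defined over $L$ is a quotient of two such functions. By the Weierstrass preparation theorem, at each $\lambda\mid\ell$ it can be written uniquely as
\begin{equation*}
f=c\,q^a\,\frac{P(q)}{P'(q)}\,u_\lambda,\qquad c\in L_\lambda^\times,\quad a\in\Z,\quad u_\lambda\in1+q\OO_\lambda[[q]],
\end{equation*}
where $P$ and $P'$ are coprime distinguished polynomials with non-zero constant terms. We put $u(f)=(u_\lambda)_\lambda\in1+qR[[q]]$. The map $f\mapsto u(f)$ is multiplicative and $G$-equivariant.

Let $x\in J_1(N)(L)$ be killed by $\ell^n$. Represent $x$ by a divisor $D$ defined over $L$, and choose $f$ with divisor $\ell^nD$. We define the \emph{Fourier coefficients} of $x$ by
\begin{equation*}
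\sum_{m\geqslant1}b_m(x)q^m=\ell^{-n}\Lambda(u(f))\bmod R[[q]].
\end{equation*}
Changing $D$ or $f$ multiplies $f$ by a constant and an $\ell^n$th power, and increasing $n$ replaces $f$ by a power. So we obtain well-defined $G$-equivariant homomorphisms
\begin{equation*}
b_m\colon J_1(N)(L)[\ell^\infty]\longrightarrow R\otimes\Q_\ell/\Z_\ell.
\end{equation*}

\begin{lemma}\label{lem bm}
We have $b_m(V_dx)=b_{m/d}(x)$, where $b_{m/d}=0$ if $d\nmid m$. If $m$ is prime to $\ell$, then $m\,b_m(x)=b_1(T_mx)$.
\end{lemma}

\begin{proof}
The operations $f(q)\mapsto f(q^d)$ and $f(q)\mapsto\prod_{\zeta^p=1}f(\zeta q^{1/p})$ preserve distinguished polynomials up to sign, so they commute with $f\mapsto u(f)$. The first one commutes with $\Lambda$, which gives the first assertion. The second one sends $\log u=\sum c_mq^m$ to $p\sum c_{pm}q^m$, and this map commutes with $\Phi$ when $p\neq\ell$. By \eqref{eq hecke}, we get for $p\neq\ell$
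\begin{equation*}
b_m(T_px)=p\,b_{pm}(x)+b_{m/p}(\dia{p}x),
\end{equation*}
the last term being absent if $p\mid N$. Thus the maps $m\,b_m$ transform under $T_p$ like the coefficients of a form of weight two, and the second assertion follows by the usual induction.
\end{proof}

Composing with $b_m$ defines $\OO$-linear maps, denoted by the same letter,
\begin{equation*}
b_m\colon W_\rho(N)\longrightarrow B:=\Hom_{\OO[G]}(\rho,\;R\otimes_{\Z_\ell}E/\OO).
\end{equation*}
Since $\ell\nmid|G|$, the functor $\Hom_{\OO[G]}(\rho,\cdot)$ is exact. By the normal basis theorem, $\rho$ occurs twice in $R\otimes E$. Hence
\begin{equation}\label{eq B}
B\cong(E/\OO)^2.
\end{equation}

\begin{proposition}\label{pro tame}
Let $w\in W_\rho(N)$. If $b_\delta(w)=0$ for every divisor $\delta$ of $N^{(\ell)}/N_\rho$, then $b_m(w)=0$ for every $m$ prime to $\ell$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem eigen}, the operator $T_m$ acts on $W_\rho(N)$ as a scalar times a monomial in the $U_p$ with $p\mid N^{(\ell)}$. By Lemma \ref{lem Up}, it acts as an $\OO$-linear combination of the $T_\delta$ with $\delta\mid N^{(\ell)}/N_\rho$. We conclude by Lemma \ref{lem bm}.
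\end{proof}

\section{Lowering the level}\label{sec descent}

In this section we assume that $\ell\mid N$, and we show that an element of $W_\rho(N)$ whose expansion is a series in $q^\ell$ comes from level $N/\ell$.

Let $A=\Gal(\overline{\Q}/\Q^\ab)$. We say that a torsion $\Z_\ell[A]$-module is \emph{Eisenstein} if $A$ acts trivially on all its composition factors, and \emph{non-Eisenstein} if $A$ acts trivially on none of them. Both properties pass to submodules, quotients and extensions, and there is no non-zero map from a module of one kind to a module of the other.

An irreducible two-dimensional representation of $G_\Q$ over $\overline{\F}_\ell$ is semisimple as an $A$-module and has no $A$-invariants, so it is non-Eisenstein. Decomposing $J_1(N)[\ell^\infty]$ according to the maximal ideals of the Hecke algebra, we therefore write it as the direct sum of an Eisenstein $G_\Q$-module and a non-Eisenstein $G_\Q$-module $J_1(N)^\nei$. The image of every element of $W_\rho(N)$ lies in $J_1(N)^\nei\otimes\OO$.

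We denote by $J(N')$ the Jacobian of the connected modular curve of the group $\Gamma(N')$, over $\Q^\ab$.

\begin{lemma}\label{lem HS}
Let $\Gamma$ be a torsion-free subgroup of $\SL_2(\Z)$ containing $\Gamma(N')$, and let $J_\Gamma$ be the Jacobian of its modular curve over $\Q^\ab$. The kernel and the cokernel of the pull-back map $J_\Gamma[\ell^n]\to J(N')[\ell^n]^\Gamma$ are Eisenstein.
\end{lemma}

\begin{proof}
The covering $Y(N')\to Y_\Gamma$ of open curves is \'etale, with group $\Delta=\Gamma/\Gamma(N')$. Its automorphisms and the cusps are defined over $\Q^\ab$. Put $\mu=\mu_{\ell^n}$. In geometric \'etale cohomology, the Hochschild--Serre sequence
\begin{equation*}
0\to H^1(\Delta,\mu)\to H^1(Y_\Gamma,\mu)\to H^1(Y(N'),\mu)^\Delta\to H^2(\Delta,\mu)
\end{equation*}
is $A$-equivariant, and $A$ acts trivially on the outer terms. By Kummer theory, $J_\Gamma[\ell^n]$ is a submodule of $H^1(Y_\Gamma,\mu)$, and the quotient embeds by residues into a sum of copies of $\Z/\ell^n\Z$ indexed by the cusps. So $A$ acts trivially on this quotient. Since $J(N')[\ell^n]^\Gamma$ is contained in $H^1(Y(N'),\mu)^\Delta$, the lemma follows.
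\end{proof}

If $f$ is invariant under $\Gamma_1(N)$, then $f(z/\ell)$ is invariant under
\begin{equation*}
\Gamma^*=\bigl\{\mat abcd\in\SL_2(\Z):a\equiv d\equiv1\bmod N,\ \ b\equiv0\bmod\ell,\ \ c\equiv0\bmod N/\ell\bigr\},
\end{equation*}
which is conjugate to $\Gamma_1(N)$ and contains $\Gamma(N)$. Let $\iota\colon J_1(N)\to J(N)$ be the map induced by $f(z)\mapsto f(z/\ell)$. Its image is fixed by $\Gamma^*$, and $\iota V_\ell$ is the natural pull-back from $J_1(N/\ell)$. By Lemma \ref{lem HS}, the maps $\iota$ and $V_\ell$ are injective on $J_1(N)^\nei$ and $J_1(N/\ell)^\nei$ respectively. Put $\tau=\mat1101$.

We will use the unbounded denominators theorem in the following form \cite[Theorem 1.0.1 and Remark 6.3.1]{CDT25}. Let $h$ be a modular form of integral weight for a subgroup of finite index in $\SL_2(\Z)$, holomorphic on $\h$ and meromorphic at the cusps. If its expansion at $\infty$ is a power series with coefficients in the ring of integers of a number field, then $h$ is modular for a congruence subgroup.

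\begin{lemma}\label{lem CDT}
Let $x\in J_1(N)(L)[\ell^\infty]$ be such that $b_m(x)=0$ for all $m$ prime to $\ell$. Then the pull-back of $(\tau-1)\iota(x)$ to $J(N')$ vanishes for some multiple $N'$ of $N$.
\end{lemma}

\begin{proof}
Let $e>1$ be a power of $\ell$ killing $x$. By the Riemann--Roch theorem, $x$ is the class of $D-r\cdot\infty$ with $D$ effective and defined over $L$. Let $f$ be the function with divisor $e(D-r\cdot\infty)$ and leading coefficient $1$. It is holomorphic on $\h$, and $f=q^{es}f_0$ with $s\in\Z$ and $f_0\in1+qL[[q]]$. The series $f_0$ has bounded denominators.

Let $\lambda$ be any finite place of $L$. Write $f_0=P\,u/P(0)$, with $P$ distinguished and $u\in1+q\OO_\lambda[[q]]$. The Tate curve defines an analytic map from the punctured open unit disc over $L_\lambda$ to $Y_1(N)$, along which $f$ pulls back to its $q$-expansion. The roots of $P$ therefore have multiplicities divisible by $e$, and $P$ is an $e$th power. If $\lambda\nmid\ell$, then $u$ is an $e$th power in $1+q\OO_\lambda[[q]]$. If $\lambda\mid\ell$, the hypothesis says that $\Lambda(u)\in e\,\OO_\lambda[[q]]+\OO_\lambda[[q^\ell]]$, so that $u$ is the product of an $e$th power and of an integral series in $q^\ell$. In both cases
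\begin{equation}\label{eq local factor}
f_0(q)=v_\lambda(q)^e\,w_\lambda(q^\ell),
\end{equation}
where $v_\lambda,w_\lambda\in1+qL_\lambda[[q]]$ have bounded coefficients. For almost all $\lambda$ we have $P=1$, and both series are integral.

Now consider the function on $X(N)$ given by
\begin{equation*}
F(z)=f\Bigl(\frac{z+1}{\ell}\Bigr)f\Bigl(\frac{z}{\ell}\Bigr)^{e-1}.
\end{equation*}
Its divisor is $e$ times a divisor representing $\tau\iota(x)+(e-1)\iota(x)=(\tau-1)\iota(x)$. So $F$ has a holomorphic $e$th root $h$ on $\h$. This root is meromorphic at the cusps, and invariant under the kernel of a character $\Gamma(N)\to\mu_e$. Put $t=e^{2\pi iz/\ell}$ and $\zeta=e^{2\pi i/\ell}$. We can normalise $h=t^{es}h_0(t)$ with $h_0\in1+tL(\zeta)[[t]]$. By \eqref{eq local factor} and the uniqueness of $e$th roots with constant term $1$, at any place above $\lambda$ we have
\begin{equation*}
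h_0(t)=v_\lambda(\zeta t)\,v_\lambda(t)^{e-1}\,w_\lambda(t^\ell).
\end{equation*}
Hence $h$ has bounded denominators. After multiplying it by an integer and by a power of the discriminant form, we can apply the unbounded denominators theorem. Thus $h$ is a function on some $X(N')$, and its divisor represents the pull-back of $(\tau-1)\iota(x)$.
\end{proof}

\begin{proposition}\label{pro descent}
The sequence
\begin{equation*}
0\longrightarrow W_\rho(N/\ell)\xrightarrow{\;V_\ell\;}W_\rho(N)\xrightarrow{\;(b_\delta)\;}\bigoplus_{\delta\mid N^{(\ell)}/N_\rho}B[\ell^k]
\end{equation*}
is exact.
\end{proposition}

\begin{proof}
The last map takes values in $B[\ell^k]$ by Lemma \ref{lem eigen}. We have seen that $V_\ell$ is injective, and the composite is zero by Lemma \ref{lem bm}.

Let $w$ be in the kernel of the last map. Take the coordinates of the elements of $w(\rho)$ with respect to a $\Z_\ell$-basis of $\OO$. They generate a finite non-Eisenstein $G$-module $U\subset J_1(N)(L)[\ell^k]$. By Proposition \ref{pro tame}, the maps $b_m$ with $\ell\nmid m$ vanish on $U$. By Lemma \ref{lem CDT}, the $A$-equivariant map $(\tau-1)\iota$ sends $U$ into the kernel of $J(N)[\ell^k]\to J(N')[\ell^k]$ for some $N'$. This kernel is Eisenstein by Lemma \ref{lem HS}, so $(\tau-1)\iota(U)=0$.

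We claim that $\Gamma^*$ and $\tau$ generate $\Gamma_1(N/\ell)$. Indeed, the group which they generate contains $\Gamma(N)$ and $\tau$, hence $\Gamma_1(N)$, and it also contains $\tau'=\mat10{N/\ell}1$. The cosets of $\Gamma_1(N)$ in $\Gamma_1(N/\ell)$ correspond to the primitive vectors modulo $N$ which are congruent to $(1,0)$ modulo $N/\ell$. If $k=1$, then $\tau$ and $\tau'$ act transitively on these vectors because they generate $\SL_2(\F_\ell)$. If $k\geqslant2$, write the vectors as $(1+\alpha N/\ell,\beta N/\ell)$ with $\alpha,\beta\in\F_\ell$. Then $\tau$ and $\tau'$ act by $\alpha\mapsto\alpha+\beta$ and $\beta\mapsto\beta+1$, and the action is again transitive.

Thus $\iota(U)$ is contained in $J(N)[\ell^k]^{\Gamma_1(N/\ell)}$. By Lemma \ref{lem HS}, the quotient of this module by the image under $\iota V_\ell$ of the $\ell^k$-torsion of $J_1(N/\ell)^\nei$ is Eisenstein. So $\iota(U)\subset\iota V_\ell(J_1(N/\ell)^\nei)$. Since $\iota$ is injective on $J_1(N)^\nei$, we get $U\subset V_\ell(J_1(N/\ell)^\nei)$. Finally $V_\ell$ is defined over $\Q$ and injective on $J_1(N/\ell)^\nei$, so $w$ lifts to an element of $W_\rho(N/\ell)$.
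\end{proof}

\section{Torsion points attached to forms of weight one}\label{sec construction}

In this section $N=N_\rho\ell^k$ with $k\geqslant1$. We write $W_\rho(N)^\ord$ for the largest submodule of $W_\rho(N)$ on which $U_\ell$ is invertible.

\begin{lemma}\label{lem injective}
The map $b_1\colon W_\rho(N)^\ord\to B[\ell^k]$ is injective.
\end{lemma}

\begin{proof}
It is enough to show that an element $w$ of the kernel which is killed by $\ell$ is zero. By Proposition \ref{pro descent}, we have $w=V_\ell w'$ with $\ell w'=0$. Now \eqref{eq hecke} shows that $U_\ell V_\ell=\ell V_1$. Hence $U_\ell w=0$, and $w=0$.
\end{proof}

By \cite[Corollary 10.2]{KW09}, there is a newform $g=\sum a_mq^m$ of weight one, level $N_\rho$ and character $\varepsilon$ such that $a_p=\tr\rho(F_p)$ for $p\nmid N_\rho$. Its coefficients lie in $\OO$. Put
\begin{equation*}
\OO_k=\OO/\ell^k\OO,\qquad\widetilde{\OO}_k=\OO_k[X]/(X^2-a_\ell X+\varepsilon(\ell)).
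\end{equation*}

\begin{lemma}\label{lem doubling}
There is an $\OO$-algebra homomorphism $\theta\colon\T[U_\ell]\to\widetilde{\OO}_k$ such that $\theta(U_\ell)=X$, and $\theta(T_p)=a_p$ and $\theta(p\dia{p})=\varepsilon(p)$ for $p\nmid N$.
\end{lemma}

\begin{proof}
Let $B_1(x)=x-\frac12$ be the first Bernoulli polynomial. For $a$ prime to $\ell$, consider the series
\begin{equation*}
G_a=-B_1\Bigl(\Bigl\{\frac{a}{\ell^k}\Bigr\}\Bigr)+\sum_{m\geqslant1}\Bigl(\sum_{\substack{d\mid m\\ d\equiv a\,(\ell^k)}}1-\sum_{\substack{d\mid m\\ d\equiv-a\,(\ell^k)}}1\Bigr)q^m.
\end{equation*}
For an odd character $\psi$ modulo $\ell^k$, the sum $\frac12\sum_a\psi(a)G_a$ is the Eisenstein series of weight one with character $\psi$ and coefficients $\sum_{d\mid m}\psi(d)$. Since $G_{-a}=-G_a$, it follows that $G_a$ is a form of weight one on $\Gamma_1(\ell^k)$, and that $\dia{c}G_a=G_{a/c}$. The form $\mathcal{E}=-\ell^kG_1$ thus has coefficients in $\Z_\ell$, and $\dia{c}\mathcal{E}\equiv c^{-1}\bmod\ell^k$ for every $c$ prime to $\ell$.

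Let $S$ be the lattice of cusp forms of weight two on $\Gamma_1(N)$ with $q$-expansion in $\OO[[q]]$. It is stable under $\T[U_\ell]$. The forms $g(z)\mathcal{E}(z)$ and $g(\ell z)\mathcal{E}(z)$ belong to $S$, and their expansions modulo $\ell^k$ are $g(q)$ and $g(q^\ell)$. They span a free $\OO_k$-module of rank two in $S/\ell^kS$, on which $p\dia{p}$ acts as $\varepsilon(p)$. On this module the operator $T_p$ is therefore given by the same formula as in weight one, and it acts as $a_p$. Finally $U_\ell$ maps $g(q^\ell)$ to $g(q)$, and maps $g(q)$ to $a_\ell g(q)-\varepsilon(\ell)g(q^\ell)$. So the module is free of rank one over $\widetilde{\OO}_k$, with $X$ acting as $U_\ell$, and this defines $\theta$.
\end{proof}

\begin{proposition}\label{pro ordinary}
The map $b_1\colon W_\rho(N)^\ord\to B[\ell^k]\cong\OO_k^2$ is an isomorphism.
\end{proposition}

\begin{proof}
By Lemma \ref{lem doubling}, the ideal $\m$ is maximal. Let $H$ be the part of $(T_\ell J_1(N)\otimes\OO)_\m$ on which $U_\ell$ is invertible. Let $T$ be the image of $\T_\m$ in $\mathrm{End}(H)$, and put $\widetilde{T}=T[U_\ell]$. The ring $\widetilde T$ is the product of the localisations of $\T[U_\ell]$ at the maximal ideals which contain $\m$ and not $U_\ell$. Since $X$ is a unit in $\widetilde{\OO}_k$, the map $\theta$ factors through $\widetilde{T}$. It sends the local ring $T$ onto $\OO_k$, with a kernel which we denote by $\p$.

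Let $f$ be a newform belonging to $\m$. Its level is $N_\rho\ell^j$ for some $j\leqslant k$, by (C2). As $\det\bar\rho$ is unramified at $\ell$, the character $\varepsilon_f$ is ramified at $\ell$, so $j\geqslant1$. On the span of the forms $f(\ell^iz)$ with $i\leqslant k-j$, the operator $U_\ell$ then has characteristic polynomial $X^{k-j}(X-a_\ell(f))$. Each newform thus contributes at most one ordinary eigenvector. By strong multiplicity one, $T\otimes E=\widetilde{T}\otimes E$ is a product of fields, and $H\otimes E$ is isomorphic to $\rho_T\otimes E$, where $\rho_T=\rho_\m\otimes T$.

Since $\bar\rho$ is absolutely irreducible, $\rho_T$ maps $T[G_\Q]$ onto the matrix algebra $M_2(T)$. The kernel of this map kills $H\otimes E$, hence $H$. So $H=\rho_T\otimes_TH_0$ for some $\widetilde{T}$-module $H_0$, which is free over $\OO$ and such that $H_0\otimes E$ is free of rank one over $T\otimes E$. Put $Q=\Hom_\OO(H_0,\OO)$, which has the same properties. By (C3) we have $\rho_T\otimes_TT/\p\cong\rho\otimes\OO_k$. The $\p$-torsion of $H\otimes E/\OO$ is therefore
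\begin{equation*}
\rho\otimes_\OO(H_0\otimes E/\OO)[\p]=\rho\otimes_\OO\Hom_\OO(Q/\p Q,E/\OO).
\end{equation*}
Together with Lemma \ref{lem injective}, this gives injections
\begin{equation}\label{eq chain}
\Hom_\OO(Q/\p Q,E/\OO)\hookrightarrow W_\rho(N)^\ord\hookrightarrow B[\ell^k]\cong\OO_k^2.
\end{equation}
It remains to show that $Q/\p Q\cong\OO_k^2$.

By \eqref{eq chain} and Nakayama's lemma, $Q$ is generated over $T$ by two elements $y_1,y_2$. Modifying them by elements of $\ell Q$, we can ensure that each of them is a basis of $Q\otimes E$ over $T\otimes E$. Suppose that $\alpha y_1+\beta y_2=0$ with $\alpha,\beta\in T$. Then $\beta Q\subset Ty_1$, so that $\beta U_\ell y_1=ty_1$ for some $t\in T$. It follows that $\beta U_\ell=t$ in $\widetilde{T}$, whence $\theta(\beta)X=\theta(t)$. As $1$ and $X$ are linearly independent over $\OO_k$, we get $\beta\in\p$. By symmetry $\alpha\in\p$. Thus $Q/\p Q$ is free over $\OO_k$ with basis $y_1,y_2$.
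\end{proof}

\section{Proof of the main results}\label{sec proof}

\begin{proof}[Proof of Theorem \ref{thm rho}]
By Lemma \ref{lem eigen}, we may assume that $\rho$ is two-dimensional and odd, and that $N_\rho\mid N$. For $i\geqslant1$ put $W^i=W_\rho(N_\rho\ell^i)^\ord$, and put $W^0=0$. We will show that the map
\begin{equation}\label{eq Psi}
\bigoplus_{\delta\mid N/N_\rho}W^{k-v_\ell(\delta)}\longrightarrow W_\rho(N),\qquad(w_\delta)\longmapsto\sum_\delta V_\delta w_\delta,
\end{equation}
is an isomorphism. By Proposition \ref{pro ordinary}, the summand of index $\delta$ is isomorphic to $(\OO/\delta'\OO)^2$, where $\delta\delta'=N/N_\rho$, so this will prove the theorem.

Let $(w_\delta)$ be non-zero, and let $\delta$ be the least index with $w_\delta\neq0$. By Lemma \ref{lem bm}, the $\delta$th Fourier coefficient of the image is $b_1(w_\delta)$, which is non-zero by Lemma \ref{lem injective}. So \eqref{eq Psi} is injective.

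Let $s=\sigma_0(N^{(\ell)}/N_\rho)$. The source of \eqref{eq Psi} has length $2s(1+2+\cdots+k)$ as an $\OO$-module. On the other hand $W_\rho(N^{(\ell)})=0$ by Lemma \ref{lem eigen}. By Proposition \ref{pro descent} and \eqref{eq B}, the length of $W_\rho(N^{(\ell)}\ell^i)$ exceeds that of $W_\rho(N^{(\ell)}\ell^{i-1})$ by at most $2si$. The length of the target is thus at most that of the source, and \eqref{eq Psi} is bijective.
\end{proof}

For the abelian part we need the case $d=1$ of \cite[Theorem 1.7]{NNWZZ26}. It states that if $M'\mid N'$ and $\ell\nmid M'\varphi(M')$, then every point of $J_1(N')(\Q(\zeta_{M'}))[\ell^\infty]$ is the class of a cuspidal divisor.

\begin{lemma}\label{lem abelian}
If $\ell\notin S_K$, then $J_1(N)(K_0)[\ell^\infty]=\CC_1(N)(K)[\ell^\infty]$.
\end{lemma}

\begin{proof}
The cusps are defined over $\Q^\ab$, so the right-hand side is contained in the left-hand side. Conversely, let $x\in J_1(N)(K_0)[\ell^\infty]$. Let $M'$ be the largest divisor of $M$ whose prime factors all divide $N$. We have $\ell\nmid M\varphi(M)$, and $J_1(N)$ has good reduction away from $N$. So the field $\Q(x)\subset\Q(\zeta_M)$ is unramified at the primes dividing $M/M'$, and it is contained in $\Q(\zeta_{M'})$. By the theorem just quoted, the pull-back of $x$ to $J_1(NM')$ is cuspidal. The covering $X_1(NM')\to X_1(N)$ has degree $M'^2$, which is prime to $\ell$. Pushing forward, we see that $x$ is cuspidal.
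\end{proof}

\begin{proof}[Proof of Theorem \ref{main thm}]
Let $\ell\notin S_K$, and let $G'$ be the commutator subgroup of $G$. Averaging over $G'$ decomposes $J_1(N)(L)[\ell^\infty]$ as a direct sum of $G$-modules $J'\oplus J''$, where $J'$ is the submodule fixed by $G'$, and
\begin{equation*}
J''\otimes\OO=\bigoplus_{\dim\rho\geqslant2}\rho\otimes W_\rho(N).
\end{equation*}
We take invariants under $\Gal(L/K)$. Those of $J'$ form the group $J_1(N)(K_0)[\ell^\infty]$, which is given by Lemma \ref{lem abelian}. Those of $J''\otimes\OO$ form the module $\bigoplus_\rho W_\rho(N)^{m_\rho}$, which is given by Theorem \ref{thm rho}. Since $\OO$ is unramified over $\Z_\ell$, a finite $\Z_\ell$-module is determined up to isomorphism by its tensor product with $\OO$. This proves the theorem.
\end{proof}

Corollary \ref{cor criterion} is immediate. If $K_0=\Q$, then $\CC_1(N)(K)$ is the group of rational points of $\CC_1(N)$, which equals $\CC_1^\Q(N)$ by \cite[Theorem 1.2]{NNWZZ26}. This gives Corollary \ref{cor order}.

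\section{The excluded primes}\label{sec excluded}

Some primes must be excluded in Theorem \ref{main thm}. Indeed, take $N$ with $J_1(N)\neq0$ and a prime $\ell$ dividing neither $N$ nor $|\CC_1(N)|$. Then the formula fails at $\ell$ for the field $K=\Q(J_1(N)[\ell])$. The following bound, however, holds at all primes. Let $M_L$ be the conductor of $L\cap\Q^\ab$.

\begin{proposition}\label{pro all primes}
For every $N$, the exponent of $J_1(N)(K)_\tors/J_1(N)(K_0)_\tors$ divides $c=\operatorname{lcm}(2,N,M_L)$.
\end{proposition}

\begin{proof}
Let $\sigma\in G_\Q$ and $\gamma\in\Gal(\overline{\Q}/L)$. We apply \eqref{eq central} to $\sigma\gamma$ and to $\sigma$, and subtract. This shows that $(\eta(\gamma)-1)\sigma^{-1}$ commutes with $G$ on $J_1(N)(L)_\tors$. Every $a\in\widehat{\Z}^\times$ with $a\equiv1\bmod c$ is of the form $\chi(\gamma)$ with $\gamma$ fixing $L$, and then $\eta(\gamma)=a$. The elements $a-1$ generate the ideal $c\widehat{\Z}$. So $G$ acts on $c\cdot J_1(N)(L)_\tors$ through its abelianisation, which implies the proposition.
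\end{proof}

\begin{remark}
The proof of Lemma \ref{lem eigen} also applies to $J_0(N)$, where the diamond operators are trivial. Its last step then shows that $J_0(N)(K)[\ell^\infty]=J_0(N)(K_0)[\ell^\infty]$ for all $N$ and all $\ell\notin S_K$. Forms of weight one are thus invisible on $J_0(N)$ at these primes.
\end{remark}

\begin{remark}
If $\ell$ is ramified in $L$, the ring $R$ is no longer \'etale and the construction of Section \ref{sec fourier} breaks down. If $\ell$ divides $|G|$, the group $G$ may have representations modulo $\ell$ which do not lift to characteristic zero. We do not know what replaces the formula of Theorem \ref{main thm} in these cases.
\end{remark}

\end{document}
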